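# Smooth Fano double spaces of index two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pukhlikov classified the rationally connected fibrations on a general Fano double space of index two and dimension at least 5, and predicted that generality is unnecessary. We prove this prediction in every dimension at least 8. We also prove the classification for general double spaces of dimension 4, and under one explicit condition in dimensions 5, 6 and 7.

## 1. Introduction

We work over $\mathbb C$. Let $M\ge4$ and $n=M-1$. Let $\sigma\colon V\to\mathbb P^M$ be the double cover $y^2=f(x)$ branched over a smooth hypersurface $W$ of degree $2n$. Then $\operatorname{Pic}V=\mathbb ZH$ and $-K_V=2H$, where $H=\sigma^*\mathcal O(1)$.

For a linear subspace $P\subset\mathbb P^M$ of codimension two, put $R_P=\sigma^{-1}(P)$, and let $\pi_P\colon V\dashrightarrow\mathbb P^1$ be the projection from $P$. Consider two properties.

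**(a)** Let $g\colon V\dashrightarrow T$ be a dominant map with $0<\dim T<M$, whose general fibre is irreducible of Kodaira dimension $-\infty$. Then $g=\beta\circ\pi_P$ for some $P$ and some birational map $\beta\colon\mathbb P^1\dashrightarrow T$.

**(b)** Every birational map from $V$ to a $\mathbb Q$-factorial terminal Fano variety of Picard number one is an isomorphism. In particular, $\operatorname{Bir}V=\operatorname{Aut}V$.

**Previous results.** Pukhlikov [P1] proved (a) for rationally connected fibre spaces, and $\operatorname{Bir}V=\operatorname{Aut}V$, when $M\ge5$ and $W$ is general. He predicted that this holds for every smooth $W$ [P1, §0.3].

In [P2] he proved this classification and (b) for $M\ge8$, allowing some quadratic singularities. That theorem still requires the second fundamental form of $W$ to have rank at least 4 at every smooth point. Neither paper covers the Fermat hypersurface, and neither settles $M=4$.

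> **Theorem.** Properties (a) and (b) hold in each of the following cases.
>
> **(I)** $M\ge8$, and $W$ is any smooth hypersurface of degree $2M-2$.
>
> **(II)** $5\le M\le7$, and every $R_P$ has canonical singularities.
>
> **(III)** $M=4$, and $W$ satisfies (G1)–(G4) below.
>
> The conditions in (II) and (III) hold on a nonempty Zariski open set of hypersurfaces.

The conditions for $M=4$ are as follows.

* **(G1)** Every $R_P$ has canonical singularities.
* **(G2)** $V$ contains no surface of odd $H$-degree at most 7.
* **(G3)** $W$ contains no line.
* **(G4)** Let $L$ be a line with $f|_L=g^2$, and let $\Pi\supset L$ be a hyperplane. Then for some $\eta\in\Pi$, the form $\partial_\eta f|_L$ is nonzero at some root of $g$, or has a simple zero at a multiple root of $g$.

Cases (I) and (III) are the main new results. Case (II) reduces the generality assumptions of [P1] to one condition. It includes the case of $M=5$ whose details are omitted in §6.3 of the arXiv version of [P1].

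We do not settle the remaining special smooth varieties with $4\le M\le7$, and we do not treat singular $W$. The theorem implies irrationality, but we do not claim that consequence as new; see [Q1, Q2] for recent approaches to irrationality through quantum cohomology.

**Method.** We use the method of maximal singularities. A projection inequality bounds the order of a maximal singularity on a hyperplane section from below. Nadel vanishing bounds the same order from above.

The projection method is due to Pukhlikov [P4] and de Fernex–Ein–Mustață [dFEM]. We extend it to projections with singular fibres. Our use of vanishing is inspired by Zhuang [Zh], and the summation over fibres in §6 comes from [P3]. Steps 1 and 2 of §5 adapt arguments of [P1, §§2–3].

## 2. Conventions and standard facts

Degrees are taken with respect to $H$. A *system* is $\mathcal M=c\Sigma$, where $c\in\mathbb Q_{>0}$ and $\Sigma$ is a linear system of Cartier divisors. Its members are the divisors $cD$ with $D\in\Sigma$. If $\Sigma$ is mobile, then $\mathcal M^2$ denotes the intersection cycle of two general members. We write $\sim$ for $\mathbb Q$-linear equivalence and "lc" for log canonical.

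A *valuation* is a positive rational multiple of some $\operatorname{ord}_E$. The log discrepancy $A_X$ is extended homogeneously. The restriction of a valuation to a subfield is trivial or is again a valuation. A *maximal singularity* of $\mathcal M$ is a valuation $v=\operatorname{ord}_E$, with $E$ exceptional, such that
$$A_X(v)-v(\mathcal M)<1 .$$

We use inversion of adjunction [Ka], Kollár–Shokurov connectedness, Nadel vanishing [La], and the following facts.

**(F1)** A linear section of $W$ of codimension $j$ has singular locus of dimension at most $j-1$, because the Gauss map of $W$ is finite. Thus hyperplane sections of $V$ have isolated singularities, and $\dim\operatorname{Sing}R_P\le1$. In all three cases of the theorem, $R_P$ is normal and irreducible. Every effective cycle $Z$ on $V$ satisfies $\operatorname{mult}_oZ\le\deg Z$.

**(F2)** Let $o$ be a smooth point. If $\operatorname{mult}_o\mathcal M\le1$, the pair is canonical and lc near $o$.

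On a surface, let $\mathcal M$ be mobile, let $C$ be a smooth curve, and let $0\le a\le1$. If $\mathcal M+(1-a)C$ is not lc at $o$, then $\operatorname{mult}_o\mathcal M^2>4a$ [Co, Theorem 3.1].

Consequently, in any dimension, a mobile system satisfies $\operatorname{mult}_o\mathcal M^2>4$ if it is not lc at $o$. The same holds if it has a maximal singularity whose centre contains $o$ and has codimension at least 3.

**(F3)** Let $X$ be a normal linear section of $V$. Let $Z$ be a proper intersection of $k$ effective $\mathbb Q$-divisors on $X$, each $\sim H$. Assume that $X$ is smooth or that $k+\dim\operatorname{Sing}X<\dim X$. Then $\operatorname{mult}_BZ\le1$ for every closed subvariety $B$ of dimension at least $k$ that misses $\operatorname{Sing}X$.

For hypersurfaces this is [P4, Proposition 5] and [Su, Proposition 2.1]. Our version follows by pulling back to the hypersurface $u^{2n}=f(x)$ via $y=u^n$, which does not decrease multiplicities.

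**(F4)** Let $C\ne C'$ be intersecting irreducible curves on a normal projective surface, with $C'^2\le0$. Then no effective divisor numerically equivalent to a multiple of $C'$ contains $C$. To see this, remove the $C'$-component, and intersect first with an ample class and then with $C'$.

**Lemma 1.** Let $\Delta$ be an effective $\mathbb Q$-divisor or a system on $\mathbb P^m$, of integer degree $r$ with $2\le r\le m$. Suppose that its non-lc locus has codimension at least $r$.

1. For any point $p$ and general hyperplanes $H_i\ni p$, the pair $(\mathbb P^m,\Delta+H_1+\dots+H_{m-r})$ is lc at $p$.
2. Every integer-valued valuation $u$ whose centre has codimension greater than $r$ satisfies $A(u)-u(\Delta)\ge1$.

*Proof.* Put $\Lambda=\bigcap H_i\cong\mathbb P^r$. By Bertini, $\Delta|_\Lambda$ is lc outside a finite set. Suppose it is not lc at $p$, and let $L\subset\Lambda$ be a general hyperplane. The non-klt locus of $(1-\varepsilon)\Delta|_\Lambda+L$ contains $L$ and has $p$ as an isolated point. The degree is less than $r+1$, so this contradicts connectedness. Inversion of adjunction gives (1).

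For (2), we may take $u=\operatorname{ord}_E$, with centre $B$. On a log resolution, blow up a component of the fibre of $E$ over a general point $p\in B$. Applying (1) to the new divisor gives $A(u)-u(\Delta)+\dim B\ge m-r$. ∎

## 3. Projection inequalities

Let $\bar v$ be a valuation centred on a smooth variety $Y$. Extend it to an algebraic closure of $\mathbb C(Y)$, and let $K$ be the completion. Every valuation centred on $Y\times\mathbb A^1$ that restricts to $\bar v$ is induced by some
$$\zeta_{a,w}\Big(\sum c_i(x-a)^i\Big)=\min_i\big(\bar v(c_i)+iw\big),$$
where $a$ is algebraic, $\bar v(a)\ge0$ and $w\in\mathbb Q_{\ge0}$. This is the point of the Berkovich line over $K$ corresponding to the disc $\bar v(x-a)\ge w$. We have
$$A_{Y\times\mathbb A^1}(\zeta_{a,w})=A_Y(\bar v)+w,\qquad \zeta_{a,w}(h)\le kw\ \text{ for $h$ monic of degree $k$}. \tag{1}$$
For the first formula, pass to a generically finite cover of $Y$ on which $a$ is defined. Then use $dx\wedge\omega=d(x-a)\wedge\omega$ for a top form $\omega$ on $Y$.

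**Lemma 2.** Let $\pi\colon X\to Y$ be flat of relative dimension one, with $X$ normal and Cohen–Macaulay and $Y$ smooth. Let $\mathcal M$ be mobile, with $Z=\mathcal M^2$ finite over $Y$. Let $v$ be a valuation with $v(\mathcal M)>0$. Put $\bar v=v|_{\mathbb C(Y)}$ and $\Phi=\bar v(\pi_*Z)$.

1. If $\pi$ is smooth at the generic point of the centre of $v$, then
$$A_X(v)-v(\mathcal M)\ge A_Y(\bar v)-\tfrac14\Phi .$$
2. Suppose $X$ is the double cover $y^2=\phi$ of $U=Y\times\mathbb A^1$, and $v$ is centred over a closed point $p\in\{\phi=0\}$. Suppose $\phi$ is not identically zero on the fibre through $p$. Then some valuation $u_1$ centred at $p$ and restricting to $\bar v$ satisfies
$$A_X(v)-v(\mathcal M)\ge\tfrac12A_Y(\bar v)+\tfrac12\big(A_U(u_1)-u_1(\phi)\big)-\tfrac14\Phi .$$

Part (1) is essentially [dFEM, Theorem 1.1]. The lemma is étale local. So if $v$ is centred at a closed point $o$, we may replace $Z$ by its germ at $o$.

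*Proof.* We use the description of analytic curves by dual graphs of semistable models [BPR]. Write $\mathcal M=c\Sigma$, and let $h_1,h_2$ be local equations of the two general divisors. On the part of the analytic curve $X_K^{\rm an}$ specializing to $X$, put
$$m(\zeta)=c\min\{\zeta(h_1),\zeta(h_2)\}.$$
This function vanishes over the generic points of the special fibre. We lift $v$ to a point of this curve.

We first show that for every finite subgraph $G$,
$$\int_G(m')^2\le\Phi. \tag{2}$$

The module $\pi_*(\mathcal O_X/(h_1,h_2))$ is Cohen–Macaulay of codimension one. Locally it is the cokernel of a square matrix whose determinant defines $c^{-2}\pi_*Z$. Base change to a discrete valuation ring extending that of $\bar v$, with algebraically closed residue field and a uniformizer of value $\delta$. The complete intersection $h_1=h_2=0$ then has length $\Phi/(c^2\delta)$.

After a finite extension, choose a regular semistable model whose dual graph contains $G$ and on which $(h_1,h_2)=\mathcal O(-\sum k_iE_i)$. The length of a complete intersection equals its Samuel multiplicity, which is
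$$-\Big(\sum k_iE_i\Big)^2=\sum_{\text{nodes}}(k_i-k_j)^2 .$$
Each edge has length $\delta$, and $m$ is linear on it, with end values $c\delta k_i$ and $c\delta k_j$. This proves (2).

*Part (1).* The points with the same specialization as $v$ form an open unit disc. By (1), $v$ is joined to the boundary by a path of length $w=A_X(v)-A_Y(\bar v)$. Integrating $|m'|\le1+(m')^2/4$ along this path gives $v(\mathcal M)\le w+\Phi/4$.

*Part (2).* Let $u=\zeta_{a,w}$ be the image of $v$. Let $w_0$ be the largest $s\le w$ for which the disc $\bar v(x-a)\ge s$ contains a root of $\phi$, and let $a_1$ be such a root. Since $\phi(p)=0$, we have $w_0>0$.

Let $w_1\ge w_0$ be the smallest number for which the open disc $\bar v(x-a_1)>w_1$ contains an odd number of roots. It exists because the roots are simple. Put $u_1=\zeta_{a_1,w_1}$.

The slope of $\zeta\mapsto\zeta(\phi)$ along a path of shrinking discs is the number of roots in the disc. Hence
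$$u_1(\phi)\ge u(\phi)+2(w_1-w_0). \tag{3}$$

A segment of even slope has two isometric preimages. A segment of odd slope has one preimage, of half the length. In either case, the integral of $(m')^2$ over the preimage is the sum of the integrals along the two conjugate lifts, each parametrized by length downstairs. The point $u_1$ adjoins a segment of odd slope, so it has exactly one preimage.

Lift the segment from $u$ to $\zeta_{a,w_0}$ to a path from $v$ to a point $v_0$. If $\mathcal E_1$ is the integral of $(m')^2$ along it, then
$$m(v)-m(v_0)\le w-w_0+\mathcal E_1/4 .$$

Next, lift the segment $\{\zeta_{a_1,s}:0\le s\le w_1\}$ through $v_0$. This lift and its conjugate join over $u_1$. Together they form a path of parameter length $2w_1$, with $m=0$ at both ends. Let $\mathcal E_2$ be the integral of $(m')^2$ along it. The inequality $|m'|\le\frac12+\frac12(m')^2$ gives
$$2m(v_0)\le w_1+\mathcal E_2/2 .$$

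The two paths share no edge, so $\mathcal E_1+\mathcal E_2\le\Phi$. Therefore
$$v(\mathcal M)\le w-w_0+w_1/2+\Phi/4 .$$
Combine this with (1), (3) and $A_X(v)=A_Y(\bar v)+w-\frac12u(\phi)$. ∎

**Lemma 3.** Let $Y$ be an affine space and $U=Y\times\mathbb A^2$. Let $\mathfrak a$ be an ideal such that $(U,\mathfrak a^c)$ is lc. Let $u$ be a valuation centred on $U$, with $u(\mathfrak a)\ge e>0$ and with nontrivial restriction $\bar u$ to $Y$. Then $A_Y(\bar u)\ge(c-2)e$.

*Proof.* Take smooth models on which the divisor of $u$ dominates the divisor of $\bar u$. Cut the upper model by two general very ample divisors. The result is generically finite over $Y$. It carries a valuation that extends $\bar u$ and agrees with $u$ on fixed generators of $\mathfrak a$.

Let $a_1,a_2$ be the restrictions to it of the coordinates $x_1,x_2$ of $\mathbb A^2$. Extend this valuation monomially, giving weight $e$ to both $x_1-a_1$ and $x_2-a_2$. Let $u'$ be the induced valuation on $U$. Taylor expansion gives $u'(\mathfrak a)\ge e$. By (1), $A_U(u')=A_Y(\bar u)+2e$, and this is at least $ce$. ∎

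## 4. A consequence of vanishing

**Lemma 4.** Assume $M\ge8$ and $j\in\{1,2\}$. Let $X$ be normal and Gorenstein. Let $S\subset X$ be a Cartier divisor isomorphic to a hyperplane section of $V$, with its double cover $\sigma\colon S\to\mathbb P^n$. Let $\mathcal M$ be a mobile system on $X$ with a maximal singularity $v$ centred in $S$. Suppose that $\mathcal M|_S\sim jH$ and that the non-lc locus of $(S,\mathcal M|_S)$ has dimension at most $j$.

Then there is an ideal sheaf $I$ on $\mathbb P^n$ with the following properties:

* $I$ is generated by forms of degree $2j$;
* its zero set has dimension at most $j$;
* every local function $g$ on $X$ with $g|_S\in I\mathcal O_S$ satisfies $v(g)\ge v(S)$.

In particular, the centre of $v$ has dimension at most $j$.

*Proof.* Put $\Delta=(1-\varepsilon)\mathcal M$, with $\varepsilon$ so small that $v$ remains maximal. Let $\mathcal J=\mathcal J(S,\Delta|_S)$ be the multiplier ideal, and let $N$ be its zero scheme. Then $\dim N\le j$.

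By local vanishing, the adjoint ideal of $(X,S+\Delta)$ surjects onto $\mathcal J$ (see the proof of [La, Theorem 9.5.1]). By definition, its sections $g$ satisfy
$$v(g)>v(S)+v(\Delta)-A_X(v)>v(S)-1 .$$
Since $v$ is integer-valued, every local function whose restriction lies in $\mathcal J$ has value at least $v(S)$.

We have $K_S=-H$ and $\sigma_*\mathcal O_S=\mathcal O\oplus\mathcal O(-n)$. So for $k\ge j-1$, Nadel vanishing shows that $H^i(\mathcal O_N(k))=0$ for $i>0$, and that $H^0(\mathcal O_S(k))\to H^0(\mathcal O_N(k))$ is onto.

Thus $\sigma_*\mathcal O_N$ is $r$-regular for $r=2j-1$, and $\sigma_*\mathcal O_N(r)$ is globally generated. Since $r<n$, every section of $\mathcal O_S(r)$ comes from $\mathbb P^n$. Hence $\mathcal O_{\mathbb P^n}\to\sigma_*\mathcal O_N$ is surjective, and is surjective on sections of degree $r$. Its kernel $I$ is therefore $2j$-regular and has the required properties. ∎

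## 5. Maximal singularities on $V$

**Proposition 5.** In cases (I)–(III), if a mobile system $\mathcal M\sim2H$ has a maximal singularity, then $\operatorname{mult}_{R_P}\mathcal M>1$ for some $P$.

*Proof.* Assume that $\operatorname{mult}_{R_P}\mathcal M\le1$ for all $P$. Let $v$ be a maximal singularity, with centre $B$. Put $Z=\mathcal M^2$, so that $\deg Z=8$.

### Step 1. Centres of codimension two

Here $\nu=\operatorname{mult}_B\mathcal M>1$, so $\deg B<8$. This degree is even, by the Lefschetz theorem if $M\ge5$ and by (G2) if $M=4$. Since $B$ is not any $R_P$, the degree $d$ of $\bar B=\sigma(B)$ is at least 2.

Restrict to the preimage of a general $\mathbb P^3$. Then $B$ and $\bar B$ become curves $C$ and $\bar C$. The direct images $\sigma_*D$ of members $D$ have degree 4 and no common component. So the lines that meet these images with total multiplicity greater than 4 along $\bar C$ cannot sweep out a surface.

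Applied to chords, this shows that $C\to\bar C$ is birational. It also shows that $\bar C$ is not a plane curve of degree at least 4. In particular $\bar B\not\subset W$, since a divisor of degree less than 8 on $W$ is a hyperplane section. Thus $\sigma^{-1}(\bar C)=C\cup C'$ and $d\in\{2,4,6\}$. Put $\nu'=\operatorname{mult}_{C'}\mathcal M$.

Suppose $d>2$, so that $\bar C$ spans $\mathbb P^3$. The chords through a general point $\xi\in\bar C$ form a ruled surface over the normalization of $\bar C$. It has a section $\Xi$ contracted to $\xi$ and a section $\Gamma$ mapping onto $\bar C$, with
$$\Xi^2=1-d,\qquad\Gamma\cdot\Xi=1,\qquad\Gamma^2=d+1 .$$

The rulings are transverse to $W$ at the points of $\bar C\cap W$. So the induced double cover is smooth along the preimages $\Gamma_\pm$ and $\Xi_\pm$ of these sections, and $\Gamma_+\cdot\Gamma_-=nd$. Label them so that $\Gamma_-$ maps onto $C'$ and meets $\Xi_-$.

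The pullback of a general member contains $\nu\Gamma_++\nu'\Gamma_-+\nu'\Xi_-$. As $\xi$ is general, the coefficient of $\Gamma_-$ is exactly $\nu'$. Intersecting the residual divisor with $\Gamma_-$ gives
$$2d-nd\nu+(nd-d-2)\nu'\ge0 .$$
Since $n\ge3$ and $\nu>1$, it follows that $\nu'>d/(2d-2)$.

If $d=6$, then $8\ge6(\nu^2+\nu'^2)>6\cdot\frac{34}{25}$, which is false.

If $d=4$, then $3(\nu+\nu')>4$. So $\bar C$ is not a smooth rational quartic, since the trisecants of such a curve sweep out a quadric. Hence $\bar C$, and therefore $\bar B$, is a complete intersection of two quadrics.

In that case, fix a quadric $Q\supset\bar B$ of rank at least 4. It is tangent to $W$ at only finitely many of its smooth points. Indeed, along a curve of tangency the two Gauss maps would agree, whereas one is given by linear forms and the other by forms of degree $2n-1$ without common zeros. So $T=\sigma^{-1}(Q\cap\mathbb P^3)$ is smooth for a general $\mathbb P^3$.

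If $d=2$, let $T$ be the preimage of the plane of $\bar C$. It is smooth by (F1).

In both remaining cases, $C+C'\sim2H$ on $T$. The intersection number $C\cdot C'$ is at least that of $C$ with the ramification curve, which is $nd$. Hence $C'^2\le(2-n)d<0$. But for a general member $D$, the effective divisor $D|_T-C\sim C'$ contains $C$. This contradicts (F4).

So $\operatorname{codim}B\ge3$. By (F2), $\operatorname{mult}_BZ>4$. By (F3), $\dim B\le1$.

### Step 2. Curves on a fourfold

Suppose that $M=4$ and $B$ is a curve. Some component $Z_i$ of $Z$ satisfies $\operatorname{mult}_BZ_i>\frac12\deg Z_i$. By Bézout's theorem for $\sigma_*Z_i$, the map $B\to\sigma(B)$ is birational, and $\sigma(Z_i)$ contains every chord of $\sigma(B)$.

If $\sigma(B)$ were not a line, then $\sigma(Z_i)$ would be a plane $P$, and $R_P$ would be singular along $B$. This contradicts (G1). So $\sigma(B)$ is a line $L$, and $\sigma^{-1}(L)=B\cup B'$ by (G3).

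Let $T$ be the preimage of a general plane through $L$. It is a smooth K3 surface, on which
$$H=B+B',\qquad B^2=B'^2=-2,\qquad B\cdot B'=3 .$$
Put $\nu=\operatorname{mult}_B\mathcal M>1$ and $a=2-\nu$. The mobile part of $\mathcal M|_T$ is $\mathcal N\sim aB+a'B'$ for some $a'$. It is nef, so $0\le a<1$. Moreover,
$$\mathcal N^2=-2a^2+6aa'-2a'^2\le\tfrac52a^2\le4a. \tag{4}$$

Let $\tilde V\to V$ be the blow-up of $B$, with exceptional divisor $E$. We use [Co, Corollary 3.5]: if a smooth threefold point of multiplicity $\nu\le2$ is the centre of a maximal singularity, then $\tilde{\mathcal M}+(\nu-1)E$ is not lc along a line in the exceptional plane. Applied to transversal threefolds, this gives an irreducible surface $\Theta\subset E$ along which $\tilde{\mathcal M}+(\nu-1)E$ is not lc. Its general fibre over $B$ contains a line.

Over $B\setminus B'$, the divisor $E$ is a product whose second factor is the $\mathbb P^2$ of planes through $L$. Suppose $\Theta$ dominates this $\mathbb P^2$. Then the strict transform of $T$ meets $\Theta$ over $B\setminus B'$. There $\mathcal N+(1-a)B$ is not lc, so (F2) contradicts (4).

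Hence $\Theta$ corresponds to the planes through $L$ in a fixed hyperplane $\Pi$. Let $T'$ be the preimage of a general such plane. It is normal by (F1) and Bertini. Since $\operatorname{mult}_\Theta\tilde{\mathcal M}>a$, the restriction $D|_{T'}$ of a general member contains $B$ with coefficient greater than $\nu+a=2$.

Locally $T'$ has the equation
$$y^2=g(s)^2+x\,h(s)+x^2(\cdots),$$
where $h=\partial_\eta f|_L$ for a general $\eta\in\Pi$. By (G4), either $B$ and $B'$ meet at a smooth point of $T'$, or they have the same tangent at an ordinary double point. In both cases their strict transforms meet on the minimal resolution. So $B\cdot B'\ge1$ and $B'^2=1-B\cdot B'\le0$. The divisor $D|_{T'}-2B\sim2B'$ now contradicts (F4).

From now on, $\operatorname{codim}B\ge4$.

### Step 3. Cases (II) and (III)

If $B$ is a curve, pass to a general hyperplane section. We may thus assume that $B$ is a point $o$ on a smooth double space of dimension $k\ge4$. Each component $Z_i$ of $Z$ with linear image is some $R_P$ or a general section of one, and so has canonical singularities.

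Embed an affine chart in $\mathbb A^{k+1}$ by the coordinates $(x,y)$, with $o$ as origin. For a linear map $\pi\colon\mathbb A^{k+1}\to\mathbb A^{k-1}$ that is finite on the germ $(Z,o)$, put
$$\Delta_i(\pi)=\frac2{\deg Z_i}\,\pi_*(Z_i,o).$$
Then $\frac14\pi_*(Z,o)$ is a convex combination of the $\Delta_i(\pi)$. We claim that $\pi$ can be chosen smooth at $o$ and such that
$$A(u)-u(\Delta_i(\pi))\ge1 \tag{5}$$
for all $i$ and all integer-valued $u$ centred at the origin. This contradicts Lemma 2(1).

If $\sigma(Z_i)$ is linear, a general $\pi$ embeds $Z_i$ in $\mathbb A^{k-1}$. The pair $(\mathbb A^{k-1},Z_i)$ is plt by inversion of adjunction. Its log discrepancies are integers, so (5) holds.

For the other components, let $\pi_0$ be $\sigma$ followed by projection from a general point, which we place at infinity. This map is smooth at $o$. The global divisor $\frac2{\deg Z_i}\pi_{0*}Z_i$ on $\mathbb P^{k-1}$ has degree 2 and coefficient $2/\deg\sigma(Z_i)\le1$. By Lemma 1, $\Delta_i(\pi_0)+H_1$ is lc at the origin for a general hyperplane $H_1$ through it.

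Push forward the germ of $Z_i\times\{\text{linear maps}\}$ at $(o,\pi_0)$. This gives an analytic family of divisors. After scaling, its member at $\pi_0$ is $\Delta_i(\pi_0)$, and its member at $\pi$ is at least $\Delta_i(\pi)$. By semicontinuity of log canonical thresholds [DK], $\Delta_i(\pi)+H_1$ is lc at the origin for $\pi$ near $\pi_0$. This implies (5). So a general $\pi$ near $\pi_0$ proves the claim.

### Step 4. Case (I)

Let $\pi\colon V\dashrightarrow\mathbb P^{M-1}$ be $\sigma$ followed by projection from a general point $\xi$. Let $\bar v$ be the restriction of $v$. The divisor $\Delta=\frac14\pi_*Z$ has degree 2, and Lemma 2(1) gives $A(\bar v)-\bar v(\Delta)<1$.

By Lemma 1, some component $L$ of $\Delta$ has coefficient $1+\gamma>1$. It must be a hyperplane. Write
$$\Delta=\gamma\cdot2L+(1-\gamma)(L+\Delta'),$$
where $\Delta'$ is effective of degree 1 and does not contain $L$. Lemma 1 applies to $L+\Delta'$, so $A(\bar v)-2\bar v(L)<1$. Put $b=\bar v(L)$. By integrality, $A(\bar v)\le2b$.

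Since $\xi$ is general, $L$ is the image of a linear component $P$ of $\sigma(Z)$. Moreover, $S=\sigma^{-1}\langle P,\xi\rangle$ is a general member of the pencil through $R=R_P$. As $v(S)=b>0$, we have $B\subset R$.

Choose coordinates with
$$P=\{x_{M-1}=x_M=0\},\qquad\xi=(0:\dots:0:1),\qquad B\not\subset\{x_0=0\}.$$
In the chart $x_0=1$ we have $v(x_M)\ge v(x_{M-1})=b$. Let $v'$ be the restriction of $v$ to $\mathbb C(x_1,\dots,x_{M-2})=\mathbb C(P)$. By (1), $A(\bar v)\ge A_P(v')+b$. Hence
$$A_P(v')\le b. \tag{6}$$

We now bound $b$ from above. Put $\mu=\operatorname{mult}_R\mathcal M\le1$. Since $S$ is general, there is a mobile system $\mathcal N\sim H$ on $S$ with
$$\mathcal M|_S=\mu R+(2-\mu)\mathcal N=\mu\,(R+\mathcal N)+(1-\mu)\,2\mathcal N .$$

The non-lc locus of $(S,2\mathcal N)$ has dimension at most 2. Otherwise it contains a closed surface missing $\operatorname{Sing}S$. Along that surface $\operatorname{mult}\mathcal N^2>1$ by (F2), contradicting (F3).

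The same bound holds for $(S,R+\mathcal N)$. Off $R$ it follows from the previous paragraph. Along $R$, inversion of adjunction reduces it to the pair $(R,\mathcal N|_R)$. A three-dimensional non-lc locus there would contain a closed curve missing $\operatorname{Sing}R$. Along that curve $\operatorname{mult}\mathcal N|_R>1$, again contradicting (F3).

By convexity, Lemma 4 applies with $j=2$. It gives quartics in $x_0,\dots,x_{M-2},x_M$ of value at least $b$. Since $v(x_M)\ge b$, setting $x_M=0$ preserves this bound. We obtain a system $\mathcal Q$ of quartics on $P\cong\mathbb P^{M-2}$ with $v'(\mathcal Q)\ge b$, whose base locus has dimension at most 2.

The centre of $v'$ has dimension at most 1. Lemma 1, with $r=M-4$, therefore gives
$$A_P(v')\ge1+\frac{M-4}4\,b>b .$$
This contradicts (6). ∎

## 6. The pencil

Fix $P$. Let $V^+\to V$ be the blow-up of $R=R_P$, and let $F_t$ be the fibres of $V^+\to\mathbb P^1$. They are hyperplane sections of $V$; write $F$ for their class. The exceptional divisor has class $H-F$, and $K_{V^+}=-H-F$.

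Near any fibre, say $t=0$, the variety $V^+$ is the double cover of $\mathbb P^n\times\mathbb A^1$ given by
$$y^2=\phi:=f(x_0,\dots,x_n,tx_n).$$
At a singular point $o$ of $F_0$ we have $\partial f/\partial x_{n+1}\ne0$. So $V^+$ is smooth at $o$ unless $x_n(o)=0$. In the latter case $\phi=f|_P+ab$, where $b=x_n$, $a(o)=0$ and $\partial a/\partial t\ne0$. Then $V^+$ has the local equation
$$ab=\psi,\qquad\psi=y^2-f|_P, \tag{7}$$
and $\psi=0$ is the equation of $R$. The quadratic part of (7) has rank at least 3.

**Proposition 6.** Let $\mathcal D\sim-K_{V^+}+lF$ be mobile, with $l>0$. Let $\tilde V\to V^+$ be a log resolution on which the strict transform $\tilde{\mathcal D}$ is free. In cases (I)–(III), the Iitaka dimension $\kappa(K_{\tilde V}+\tilde{\mathcal D})$ equals 1.

*Proof.*

### Step 1. Maximal singularities are vertical

We show that $\mathcal D|_F\sim H$ has no maximal singularity on a general fibre $F$. A centre of codimension two is excluded by (F2) and (F3); note that $F$ is smooth if $M=4$. A smaller centre not contained in $\operatorname{Sing}F$ is excluded by (F2), since $\deg(\mathcal D|_F)^2=2$.

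A singular point $o$ of a general fibre lies on a singular curve of $V^+$ transverse to $F$. So it is a quadratic singularity of $F$ of rank at least 3, and a general surface section through $o$ is $\mathbb C^2/\pm1$. If $o$ were the centre of a maximal singularity, the restriction of $\mathcal D$ to this surface would not be lc. Applying (F2) on $\mathbb C^2$ would give $\operatorname{mult}_o(\mathcal D|_F)^2>2$, contradicting (F1).

We record one more observation. At any point $o\in F_t$, a general member $D$ satisfies
$$\operatorname{mult}_o(D\cdot F_t)\le2. \tag{8}$$
If $F_t$ is singular at $o$ and $V^+$ is smooth there, this gives $\operatorname{mult}_oD\le1$. So the centre of a maximal singularity either meets the smooth locus of its fibre or is a point of type (7).

### Step 2. In cases (II) and (III) there are no maximal singularities

For a prime divisor $G\subset F_t$, put $D_G=\frac2{\deg G}G$. This divisor is lc at every smooth point $o$ of $F_t$:

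* If $\sigma(G)$ is linear, then $G$ is some $R_{P'}$, and inversion of adjunction applies.
* If $\sigma(G)$ is not linear and $\sigma$ is étale at $o$, apply Lemma 1 to $\sigma_*D_G$.
* Otherwise, let $T\subset F_t$ be the preimage of the tangent hyperplane to the branch divisor at $\sigma(o)$. It is irreducible and singular at $o$, so $2\operatorname{mult}_oD_G\le\deg(D_G\cdot T)=2$.

The divisor $D|_{F_t}$ is a convex combination of such $D_G$. By inversion of adjunction, no centre meets the smooth locus of $F_t$.

Now let $o$ be a point of type (7), and write $z$ for the variables of $\psi$. The tangent cone $ab=\psi_2(z)$ is an irreducible quadric. Write $D=\frac1m\{h=0\}$. By (8), the order $k$ of $h$ in the local ring is at most $m$.

For a constant vector $\gamma$, the automorphism
$$(a,b,z)\mapsto\Big(a,\ b+\frac{\psi(z+a\gamma)-\psi(z)}a,\ z+a\gamma\Big)$$
takes the $a$-axis to a curve with tangent $(1,\psi_2(\gamma),\gamma)$. For general $\gamma$ this is a general direction in the tangent cone. So we may assume that $h$ has order exactly $k$ on the $a$-axis.

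On $\{b=0\}\cong R\times\mathbb A^1$, the function $h$ is then a unit times a monic polynomial of degree $k$ in $a$. Since $R$ is canonical and $k\le m$, formula (1) shows that $(R\times\mathbb A^1,D)$ is lc. Hence $(V^+,D+\{b=0\})$ is lc at $o$. So no maximal singularity is centred at $o$.

### Step 3. An estimate in case (I)

Let $\lambda_t$ be the maximum of $0$ and the numbers
$$\frac{v(\mathcal D)-A_{V^+}(v)+1}{v(F_t)},$$
where $v$ runs over the exceptional divisors of $\tilde V$ lying over $t$. Put $Z=\mathcal D^2$, and let $Z_t$ be its part contained in $F_t$. We claim that
$$\lambda_t>0\quad\Longrightarrow\quad\deg Z_t>4\lambda_t+6. \tag{9}$$

Take $t=0$, let $v$ attain $\lambda_0$, and put $e=v(t)$. By (F2) and (F3), the non-lc locus of $(F_0,\mathcal D|_{F_0})$ has dimension at most 1. Apply Lemma 4 with $j=1$. The centre of $v$ has dimension at most 1, and we obtain an ideal $I$ generated by quadrics of value at least $e$. By Lemma 1, its log canonical threshold is at least $(n-1)/2\ge3$.

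Choose general affine coordinates $z_1,\dots,z_n$ on $\mathbb P^n$. Consider the affine spaces with the following coordinates:
$$U:(z_1,\dots,z_n,t),\qquad Y:(z_2,\dots,z_n,t),$$
$$Y_1:(z_3,\dots,z_n,t),\qquad Y_2:(z_2,\dots,z_n).$$
Let $\bar v$ be the restriction of $v$ to $Y$. Let $\alpha_i$ be the log discrepancy of its restriction to $Y_i$.

The ideal $(I,t)$ on $U$ has threshold at least 4 and value at least $e$. So Lemma 3 gives $\alpha_i\ge2e$. Also, $\alpha_i$ is at least the codimension of the centre in $Y_i$, which is at least $M-3\ge5$. Thus
$$\alpha_1,\alpha_2\ \ge\ \alpha:=\max\{2e,5\}.$$

Let $\pi$ be the projection from this chart of $V^+$ to $Y$. Near $t=0$ the cycle $Z$ is finite over $Y$, and
$$\pi_*Z=(\deg Z_0)\{t=0\}+\pi_*Z^h,$$
where $Z^h$ is the horizontal part. The divisor $\pi_*Z^h$ has degree 2 on the fibres over the $t$-line. As the coordinates are general, the equations of its components are monic in $z_2$ near $t=0$. So (1) gives
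$$\bar v(\pi_*Z)\le e\deg Z_0+2\theta,\qquad\theta:=A_Y(\bar v)-\alpha_1\ge0 .$$

We deduce that
$$A_{V^+}(v)-v(\mathcal D)\ge\alpha-\tfrac e4\deg Z_0. \tag{10}$$
If the centre meets the smooth locus of $F_0$, then $\pi$ is smooth at its generic point, and (10) follows from Lemma 2(1).

Otherwise the centre is a point of type (7), and we use Lemma 2(2). The fibre of $U\to Y_2$ through the centre is the $(z_1,t)$-plane. On it, the quadratic part of $\phi$ is $c\,tz_1+c'z_1^2$ with $c\ne0$. So the branch curve has a node and is lc.

Base change to a smooth model of $Y_2$ on which the restriction of $v$ is given by a divisor. By inversion of adjunction, the branch divisor plus the preimage of this divisor is lc there. Hence $A_U(u_1)-u_1(\phi)\ge\alpha_2$. Lemma 2(2) now gives
$$A_{V^+}(v)-v(\mathcal D)\ge\tfrac12(\alpha_1+\theta)+\tfrac12\alpha_2-\tfrac14(e\deg Z_0+2\theta),$$
which implies (10).

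The left side of (10) equals $1-\lambda_0e$. Therefore
$$\deg Z_0\ge4\lambda_0+\frac{4(\alpha-1)}e .$$
The last term is at least $8$ if $e\le2$, and at least $8-4/e>6$ if $e\ge3$. This proves (9).

### Step 4. Conclusion

Since $\mathcal D\sim H+(l+1)F$ and $H$ is nef,
$$\sum_t\deg Z_t\le Z\cdot H^{M-2}=4l+6 .$$
So (9) gives $\sum\lambda_t<l$ in case (I). In cases (II) and (III) all $\lambda_t$ vanish.

By Step 1 and the definition of $\lambda_t$,
$$K_{\tilde V}+\tilde{\mathcal D}\sim\Big(l-\sum\lambda_t\Big)F+(\text{an effective divisor}).$$
Hence $\kappa\ge1$. The direct image of this class on $V^+$ is $lF$, so $\kappa\le1$. ∎

## 7. Proof of properties (a) and (b)

Let $\mathcal M\sim2H$ be mobile. Put $\kappa(s)=\kappa(K_{\tilde V}+s\tilde{\mathcal M})$, computed on any smooth model where $\tilde{\mathcal M}$ is free. Then one of the following holds:

1. $\mathcal M$ has no maximal singularity, and $\kappa(1)=0$.
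2. $\mathcal M$ is composed with some $\pi_P$.
3. $\kappa(s)=1$ for some $s>0$.

Indeed, if there is a maximal singularity, Proposition 5 gives $P$ with $\mu=\operatorname{mult}_{R_P}\mathcal M>1$. The strict transform on $V^+$ has class $(2-\mu)H+\mu F$, so $\mu\le2$. If $\mu=2$, alternative 2 holds. Otherwise divide by $2-\mu$ and apply Proposition 6.

**Proof of (a).** Let $\mathcal M$ be the suitably scaled pullback of a very ample system on a projective model of $T$. Restricting to a general fibre shows that $\kappa(s)=-\infty$ for all $s$. So alternative 2 holds, and $\mathbb C(T)\subset\pi_P^*\mathbb C(\mathbb P^1)$. These fields are equal because the general fibre of $g$ is irreducible.

**Proof of (b).** Let $V'$ be the Fano variety, and let $\mathcal M$ come from a very ample system on $V'$. Then $\kappa(s)\in\{-\infty,0,M\}$ for all $s$, so alternative 1 holds. Since $\kappa(1)=0$, the corresponding system on $V'$ has class $-K_{V'}$.

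On a common resolution, $K_{\tilde V}+\tilde{\mathcal M}$ is equivalent to an effective $V$-exceptional divisor. As $V'$ is terminal, it is also equivalent to an effective divisor containing every $V'$-exceptional divisor. Since $\kappa(1)=0$, these two divisors coincide.

So every $V'$-exceptional divisor is $V$-exceptional. The Picard numbers agree, so the converse holds too. The map is thus an isomorphism in codimension one between Fano varieties, and hence an isomorphism. ∎

## 8. The conditions hold for general $W$

**Case (II).** Put $N=M-2\ge3$. At a singular point $p$, write $R_P$ as $y^2=g(z_1,\dots,z_N)$. Suppose the 3-jet of $g$ is not the cube of a linear form, where zero counts as a cube. Then a general surface section through $p$ has an isolated singularity of type $A$ or $D$, so $R_P$ is canonical at $p$.

Being a cube imposes $\binom{N+3}3-N$ conditions on $f$. This exceeds $3N+2$, the dimension of the family of pairs $(p,P)$.

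**(G1).** A plane sextic with a non-simple singularity has a point of multiplicity at least 4, has two infinitely near triple points, or is nonreduced. These loci have codimension at least 8, 9 and 11, respectively. Planes in $\mathbb P^4$ depend on only 6 parameters.

**(G2).** The monodromy acts irreducibly on the primitive part of $H^4(V,\mathbb Q)$, which is spanned by one orbit of vanishing cycles (see [CT]). Also $h^{3,1}(V)\ne0$. So on a very general $V$, every integral Hodge class in $H^4$ is a rational multiple of $H^2$. It is an integral multiple because $H^4=2$. The existence of a surface of given degree is a constructible condition, so (G2) holds on a nonempty open set.

**(G3).** Containing a given line imposes 7 conditions, and lines depend on 6 parameters.

**(G4).** Flags $L\subset\Pi$ depend on 8 parameters. For a fixed flag, failure of (G4) imposes $3+6$, $4+6$ or $5+4$ conditions on $f$, according as $g$ has three, two or one distinct roots. The first summand counts conditions on $f|_L$, and the second counts conditions on its two normal derivatives in $\Pi$. Each total exceeds 8.

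This completes the proof of the theorem. ∎

## References

[BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).

[Co] A. Corti, *Singularities of linear systems and 3-fold birational geometry*, LMS Lecture Note Ser. 281 (2000), 259–312.

[CT] J. Carlson, D. Toledo, *Discriminant complements and kernels of monodromy representations*, Duke Math. J. 97 (1999).

[dFEM] T. de Fernex, L. Ein, M. Mustață, *Bounds for log canonical thresholds with applications to birational rigidity*, Math. Res. Lett. 10 (2003).

[DK] J.-P. Demailly, J. Kollár, *Semi-continuity of complex singularity exponents and Kähler–Einstein metrics on Fano orbifolds*, Ann. Sci. ÉNS 34 (2001).

[Ka] M. Kawakita, *Inversion of adjunction on log canonicity*, Invent. Math. 167 (2007).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

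[P1] A. V. Pukhlikov, *Birational geometry of Fano double spaces of index two*, Izv. Math. 74 (2010), 925–991; arXiv:0812.3863.

[P2] A. V. Pukhlikov, *Birational geometry of singular Fano double spaces of index two*, Sb. Math. 212 (2021), 551–566; arXiv:1912.04817.

[P3] A. V. Pukhlikov, *Birational automorphisms of three-dimensional algebraic varieties with a pencil of del Pezzo surfaces*, Izv. Math. 62 (1998), 115–155.

[P4] A. V. Pukhlikov, *Birationally rigid Fano hypersurfaces*, Izv. Math. 66 (2002).

[Q1] *A quantum connection approach to rationality*, arXiv:2610.06669.

[Q2] *Irrational families of Fano weighted complete intersection fourfolds*, arXiv:2610.18489.

[Su] F. Suzuki, *Birational rigidity of complete intersections*, Math. Z. 285 (2017); arXiv:1507.00285.

[Zh] Z. Zhuang, *Birational superrigidity and K-stability of Fano complete intersections of index one*, Duke Math. J. 169 (2020).
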